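\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\be}{\mathbf e}
\newcommand{\bff}{\mathbf f}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\AJ}{\operatorname{AJ}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\RZ}{\operatorname{RZ}}
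\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\spn}{\operatorname{sp}}
\newcommand{\ch}{\operatorname{ch}}

\title[Special cycles on orthogonal Shimura varieties]{A non-vanishing theorem for cohomologically trivial special cycles on orthogonal Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every orthogonal Shimura variety over $\Q$ of odd dimension $2r-1\ge 3$ has, at a suitable level, a cohomologically trivial special cycle of codimension $r$ with non-zero $\ell$-adic Abel--Jacobi class. As an application, we show that the tautological ring of the moduli space of quasi-polarized K3 surfaces does not always inject into cohomology: the kernel in codimension $10$ has unbounded dimension as the degree varies.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}
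In \cite{Ku1}, Kudla defined special cycles of every codimension on the Shimura variety of a quadratic space of signature $(n,2)$. Their generating series is a Siegel modular form, in cohomology by Kudla and Millson \cite{KM} and in the Chow group by W.~Zhang \cite{Zh} and Bruinier and Westerholt-Raum \cite{BR}. For $n=2r-1$ and codimension $r$, Kudla's program \cite{Ku2} predicts that the second series contains more information than the first, the difference being governed by central derivatives of $L$-functions. For $r=1$ this is known from the Gross--Zagier formula and its relatives \cite{GKZ}, \cite{KRY}. For unitary groups, formulas of this kind were proved by Li and Liu \cite{LL} and by Disegni and Liu \cite{DL}; they produce non-zero cycles when a derivative is known not to vanish. For orthogonal groups of general rank, the archimedean terms and the terms at good primes of the expected formula were computed by Garcia and Sankaran \cite{GS}, Bruinier and Yang \cite{BY}, and Li and Zhang \cite{LZ}. To our knowledge, however, it has not been shown in this generality that a cohomologically trivial special cycle can be non-zero.

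The case $n=19$ includes the moduli space $\cF_{2d}$ of quasi-polarized K3 surfaces of degree $2d$. Its tautological ring $\mathsf R^*(\cF_{2d})$, a subring of the rational Chow ring, was introduced by Marian, Oprea and Pandharipande \cite{MOP}, and Pandharipande and Yin \cite{PY} proved that it is generated by Noether--Lefschetz loci. The cycle class map on this ring is injective in codimension one (see \cite{BLMM}). Canning, Oprea and Pandharipande \cite{COP} proved that it is injective in all codimensions for $d=1$.

In this paper we prove the non-vanishing for all $r\ge2$, with no hypothesis on $L$-functions, and deduce that the injectivity of \cite{COP} fails for infinitely many $d$. We do not use real or $p$-adic heights. We insert a quadratic automorphic character as a weight in the intersection pairing of two special cycles, and take the result in the ideal class group of the corresponding quadratic field. This pairing has no archimedean term and no terms at the bad primes. When the level is deep, a single product of weighted orbital integrals is left, and we can arrange that it gives a non-trivial ideal class.

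Several ingredients have earlier sources. Pairings with values in class groups were studied for abelian varieties by Mazur and Tate \cite{MT}, and the use of \'etale cup products for height pairings is due to Beilinson \cite{Be}. The expansion of the intersection by Gram matrices is Kudla's \cite{Ku2}. Hecke operators are used to remove cohomology classes as in \cite{LL}. Isolating one intersection by a congruence condition goes back to Millson and Raghunathan \cite{MR}, and our characters of congruence subgroups and their intertwining are of the kind introduced by Howe \cite{Ho}.

\subsection{Description of main results}
Let $r\ge2$ and $n=2r-1$. Let $V$ be a quadratic space over $\Q$ of signature $(n,2)$, let $G=\SO(V)$, and let $\cD$ be the space of oriented negative planes in $V\otimes\mathbb R$. For a compact open subgroup $K\subset G(\A_f)$, let $X_K$ be the canonical model over $\Q$ of $G(\Q)\backslash\cD\times G(\A_f)/K$. We write $\CH^r(X_K)$ for its Chow group with complex coefficients; it injects into the Chow group of $X_{K,\C}$. If $K$ is not neat, Chow groups and cohomology are the invariants in those of a neat cover.

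For a tuple $\bx=(x_j)$ of vectors, let $T(\bx)=((x_j,x_k))$ be its Gram matrix. Let $T$ be a positive definite rational matrix of size $r$, and $\varphi$ a $K$-invariant Schwartz function on $V(\A_f)^r$. The special cycle $Z(T,\varphi)$ is the cycle on $X_K$ whose inverse image in $\cD\times\{g\}$ is
\[
\sum_{\bx\in V^r,\ T(\bx)=T}\varphi(g^{-1}\bx)\,\{z\in\cD\mid z\perp\bx\}.
\]
It is defined over $\Q$, compatible with pull-back in the tower, and $G(\A_f)$-equivariant in $\varphi$ (\cite{Ku1}). For a prime $\ell$ we fix $\overline\Q_\ell\cong\C$. A class $z\in\CH^r(X_K)$ with trivial image in $H^{2r}(X_K(\C),\C)$ then has an Abel--Jacobi class
\[
\AJ_\ell(z)\in H^1\bigl(\Q,H^{n}(X_{K,\overline\Q},\overline\Q_\ell(r))\bigr).
\]

\begin{thm}\label{main}
For every sufficiently large prime $\ell$, there exist a neat $K$ and a $K$-invariant Schwartz function $\varphi$, vanishing on tuples with singular Gram matrix, such that
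\begin{itemize}
\item[(1)] $Z(T,\varphi)$ is cohomologically trivial for every positive definite $T$;
\item[(2)] $\AJ_\ell(Z(T,\varphi))\ne0$ for some $T$. In particular this cycle is non-zero in $\CH^r(X_K)$.
\end{itemize}
\end{thm}

By the modularity theorem of \cite{BR}, this has the following consequence.

\begin{cor}
For suitable $K$ and $\varphi$, the series $\sum_TZ(T,\varphi)e^{\pi i\tr(T\tau)}$ is a non-zero Siegel modular form of degree $r$ and weight $r+\frac12$ with values in $\CH^r(X_K)$, and its image in cohomology is zero.
\end{cor}

\subsubsection{Moduli of K3 surfaces}
As in \cite{PY}, we identify $\cF_{2d}$ with its period space. The level in Theorem~\ref{main} can be controlled well enough to reach these spaces.

\begin{thm}\label{K3}
Let $d$ and $h$ be positive integers and $p$ a prime not dividing $2d$. There exists $N$ such that, for every positive integer $c$ divisible by $p^N$, the kernel of the cycle class map
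\[
\mathsf R^{10}(\cF_{2dc^2})\longrightarrow H^{20}(\cF_{2dc^2},\Q)
\]
has dimension at least $h$.
\end{thm}

The classes we find are linear combinations of Noether--Lefschetz loci of Picard rank $11$. Our method does not apply to $\cF_{2d}$ with $d$ square-free, and we do not decide whether the classes are algebraically equivalent to zero.

\subsection{Organization of paper}
In \S\ref{sec:test} we choose a quadratic field, two test functions and a Gram matrix of size $2r$. In \S\ref{sec:coh} we define the weighted pairing and show that it vanishes if a certain Abel--Jacobi class is torsion. In \S\ref{sec:geom} we compute the pairing by intersection theory and find that it is non-zero. The main theorems are deduced in \S\ref{sec:proof}. Two local statements, Theorem~\ref{local} and Proposition~\ref{fixed}, are used on the way and proved in \S\ref{sec:local}.

\subsection{Notation}
We fix an even lattice $L\subset V$. The letter $w$ denotes a prime, and $L_w=L\otimes\Z_w$, $V_w=V\otimes\Q_w$. The spinor norm is $\spn$, and $\ch_A$ is the characteristic function of $A$. Groups act on functions by $(g\varphi)(\bx)=\varphi(g^{-1}\bx)$. A $2r$-tuple is written $\bx=(\bx_1,\bx_2)$ with $r$-tuples $\bx_i$. A hyperbolic tuple $(\be,\bff)$ is one with $T(\be)=T(\bff)=0$ and $(e_j,f_k)=\delta_{jk}$. We often use the following remark. If $\bx\in L_w^{2r}$ and $\det T(\bx)\in\Z_w^\times$, then
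\begin{equation}\label{unique}
g\in G(\Q_w),\quad g^{-1}\bx\in L_w^{2r}\quad\Longrightarrow\quad g\in\SO(L_w).
\end{equation}
Indeed, $L_w$ and $gL_w$ are both orthogonal sums of the span of $\bx$ and a lattice in the line $\bx^\perp$, and they have the same determinant.

\section{Construction of the test functions}\label{sec:test}

\subsection{Auxiliary data}
By the \emph{K3 case} we mean that $r=10$ and $L=M\oplus\Z u$, where $M$ is even unimodular of signature $(18,2)$ and $(u,u)=2d$. Then every $M_w$ has a hyperbolic basis. In all cases we choose, in this order:
\begin{itemize}
\item[(i)] an odd prime $p$ such that $L_p$ is self-dual;
\item[(ii)] a prime $q\equiv1\pmod p$ such that $L_q$ is self-dual;
\item[(iii)] a prime $\ell$ not dividing $p(p-1)\,\#\SO(L/qL)$;
\item[(iv)] an imaginary quadratic field $F$, with class number divisible by $\ell$, in which all primes dividing $2pq\ell\det L$ are inert.
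\end{itemize}
Such an $F$ exists by \cite[Theorem 1]{Ya}, which provides imaginary quadratic fields with an ideal class of any given order and with prescribed decomposition of finitely many primes. Let $D$ be its discriminant, which is odd, and $\chi=\prod\chi_w$ its quadratic idele class character. Let $S$ be the set of primes dividing $2pq\ell D\det L$, and put $B=\operatorname{Spec}\mathcal O_F[1/S]$. Let $\Lambda$ be the ring of integers of $\Q_\ell(\mu_p,\sqrt q)$. No prime of $S$ splits in $F$, and $\ell$ is odd. Hence the Kummer sequence gives an injection
\begin{equation}\label{kummer}
\Cl(F)\otimes\Lambda=\operatorname{Pic}(B)\otimes\Lambda\hookrightarrow H^2(B,\Lambda(1)).
\end{equation}

The group $G$ is split over $\Q_q$. By the Satake isomorphism we identify its spherical Hecke algebra over $\Lambda$ with the Weyl invariants in $\Lambda[t_1^{\pm1},\dots,t_r^{\pm1}]$. Put
\[
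H(x)=\prod_{j=1}^r(x-q^{n/2}t_j)(x-q^{n/2}t_j^{-1}),\qquad P=H(q^r)H(-q^r).
\]

At $p$, write $\bar L=L/pL$ as an orthogonal sum $\F_{p^{2r}}\oplus\F_pu_0$, where the first summand has the form $\operatorname{Tr}(ab^{p^r})$. Let $\beta\in\F_{p^{2r}}$ be a square root of a generator of $\F_{p^r}^\times$. Let $\bar\xi\in\mathfrak{so}(\bar L)$ act by $\beta$ on the first summand and by $0$ on the second. Its characteristic polynomial is $x\bar f(x)$ with $\bar f$ irreducible. Put $\bar U_1=\F_{p^r}$ and $\bar U_2=\beta\F_{p^r}$. These subspaces are non-degenerate and orthogonal to each other, and we have:
\begin{itemize}
\item[(a)] $\bar\xi(\bar U_i^\perp)\subset\bar U_i$ for $i=1,2$;
\item[(b)] no non-zero totally isotropic subspace of $\bar L$ is stable under $\bar\xi$;
\item[(c)] no non-zero isotropic vector is orthogonal to both $\bar U_1$ and $\bar U_2$.
\end{itemize}
Let $\psi$ be a character of $\Q_p$ with kernel $\Z_p$, and let $\fg=\mathfrak{so}(L_p)$. For $m\ge1$, let $J_m\subset\SO(L_p)$ be the principal congruence subgroup of level $p^m$. For any lift $\xi\in\fg$ of $\bar\xi$,
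\[
\theta_m(g)=\psi\bigl(p^{-m-1}\tr(\xi(g-1))\bigr)
\]
is a character of $J_m/J_{m+1}\cong\mathfrak{so}(\bar L)$, independent of the lift.

\subsection{Local test functions}

\begin{thm}\label{local}
Let $w\in S$. There is a non-empty open set $\Xi_w\subset L_w^{2r}$ of tuples with non-singular Gram matrix with the following property. For $\bx\in\Xi_w$, there are an open subgroup $K_w\subset\SO(L_w)$, a unit $c_w\in\Lambda^\times$, and $\Lambda$-valued Schwartz functions $\varphi_{1,w},\varphi_{2,w}$ supported in $L_w^r$ such that
\begin{equation}\label{orb}
\varphi_{1,w}(g^{-1}\bx_1)\,\varphi_{2,w}(g^{-1}\bx_2)=c_w\ch_{K_w}(g),\qquad g\in G(\Q_w).
\end{equation}
These data can be taken as follows.
\begin{itemize}
\item[(1)] For $w=p$, the set $\Xi_p$ consists of the tuples with $\bx_i\bmod p$ a basis of $\bar U_i$. For any $m\ge1$ we may take $K_p=J_m$. The function $\varphi_{i,p}$ is supported in $\bx_i+p^mL_p^r$, and $J_m$ acts on $\varphi_{1,p}$ by $\theta_m$ and on $\varphi_{2,p}$ by $\theta_m^{-1}$.
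\item[(2)] For $w=q$, the set $\Xi_q$ contains a hyperbolic tuple, $K_q=\SO(L_q)$, and $\varphi_{1,q}=\varphi_{2,q}=P^2\phi$ with $\phi=\ch_{q^4L_q^r}$.
\item[(3)] For $w\ne p,q$, both functions are $K_w$-invariant and $\spn$ is trivial on $K_w$. We may require $\Xi_w$ to contain any given tuple in $L_w^{2r}$ with non-singular Gram matrix. In the K3 case we may instead require that $\Xi_w$ contains a hyperbolic tuple and that $\varphi_{1,w}=\ch_{L_w^r}$.
\end{itemize}
\end{thm}

In the K3 case we always take the second option in (3).

\subsection{The Gram matrix}

\begin{prop}\label{gram}
For a suitable choice of the sets $\Xi_w$, there are a prime $v\notin S$ and a positive definite integral matrix $T$ of size $2r$, with diagonal blocks $T_1,T_2$ of size $r$, such that:
\begin{itemize}
\item[(1)] $v\mathcal O_F=\fv\bar\fv$, and the class $[\fv]$ is non-zero in $\Cl(F)/\ell$;
\item[(2)] $T=T(\bx_w)$ with $\bx_w\in\Xi_w$, for each $w\in S$;
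\item[(3)] $v^{-1}\det T$ is a unit of $\Z[1/S]$, and $v\nmid\det T_1\det T_2$.
\end{itemize}
Moreover, the positive definite space $V'=T\oplus\langle\det V\det T\rangle$ is isometric to $V$ at every prime other than $v$, and $V_v$ does not represent $T$.
\end{prop}

\begin{proof}
Pick $\bx_w^0\in\Xi_w$, put $\delta_w=\det T(\bx_w^0)$, and put $s=\prod_{w\in S}w^{\ord_w\delta_w}$. We can arrange that
\begin{equation}\label{sign}
\prod_{w\mid D}\Bigl(\frac{\delta_w/s}{w}\Bigr)=1.
\end{equation}
In the K3 case, take $\bx_w^0$ hyperbolic for all $w\ne p$; then $s=1$ and $\delta_w=(-1)^{10}=1$ for $w\mid D$. In general, $L_w$ is self-dual for $w\mid D$, so the first option in Theorem~\ref{local} (3) allows $\delta_w$ to be a unit in either square class.

By \eqref{sign}, a prime $v$ that is close to $\delta_w/s$ in $\Z_w^\times$ for all $w\in S$ splits in $F$. Complex conjugation acts on $\Cl(F)/\ell$ by $-1$, so the corresponding class field meets the maximal abelian extension of $\Q$ in $F$. By Chebotarev's theorem there are such primes $v$ satisfying (1). Multiplying the first vector of $\bx_w^0$ by the square root of $sv/\delta_w$ near $1$, we obtain a tuple of $\Xi_w$ whose Gram matrix $T_w$ has determinant $sv$.

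At $v$, take an orthogonal basis $y_1,\dots,y_{2r}$ with norms $1,\dots,1,\kappa,sv/\kappa$, where $\kappa\in\Z_v^\times$. Let $T_v$ be the Gram matrix of $y_1,\dots,y_{2r-1},y_1+y_{2r}$. Its diagonal blocks are unimodular and its Hasse invariant is $(\frac\kappa v)$. At the remaining primes put $T_w=\operatorname{diag}(1,\dots,1,sv)$. Choose $\kappa$ so that the product of all these Hasse invariants is $1$. Then there is a positive definite $\Z$-lattice with completions $T_w$ (\cite[72:1, 81:14]{OM}). Let $T'$ be the Gram matrix of a basis. We have $\det T'=sv$, so $T_w={}^t\gamma_wT'\gamma_w$ with $\gamma_w$ integral of determinant $\pm1$. Every $\Z_w$-lattice admits a reflection (\cite[91:4]{OM}), so we may assume $\det\gamma_w=1$. Take $\gamma\in\mathrm{SL}_{2r}(\Z)$ close to $\gamma_w$ for $w\in S\cup\{v\}$, and put $T={}^t\gamma T'\gamma$. The map $\bx\mapsto T(\bx)$ is open on $\Xi_w$, so (2) and (3) hold.

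The spaces $V'$ and $V$ have the same determinant. They are isometric at $w\in S$ by (2), and at $w\notin S\cup\{v\}$ because both contain self-dual lattices. Their Hasse invariants differ at infinity, hence also at $v$. If $V_v$ represented $T$, it would be isometric to $V'_v$.
\end{proof}

We fix $v$ and $T$, and let $m$ be any integer with
\begin{equation}\label{deep}
p^m>2\max\nolimits_jT_{jj}.
\end{equation}
For $w\in S$ we take the data of Theorem~\ref{local} attached to $\bx_w$ and $m$. For $w\notin S$ we put $K_w=\SO(L_w)$ and $\varphi_{i,w}=\ch_{L_w^r}$. If also $w\ne v$, we choose $\bx_w\in L_w^{2r}$ with Gram matrix $T$; by \eqref{unique}, formula \eqref{orb} then holds with $c_w=1$. Put $\varphi_i=\bigotimes_w\varphi_{i,w}$, and let $\omega_i$ be its support.

\section{The weighted pairing: The cohomological side}\label{sec:coh}

\subsection{Integral models}\label{models}
Let $\tilde G=\GSpin(V)$, with similitude character $\nu$. For $w\ne p$, let $\tilde K_w$ be the group of lifts of elements of $K_w$ with $\nu\in\Z_w^\times$. Let $\tilde K_p$ be the group of lifts of elements of $J_m$ that are congruent to $1$ modulo $p$ in $\GSpin(L_p)$. The map $\tilde K_w\to K_w$ is onto, with kernel $\Z_w^\times$ for $w\ne p$ and $1+p\Z_p$ for $w=p$. The group $\tilde K=\prod\tilde K_w$ is neat.

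Let $Y$ be the Shimura variety of $\tilde G$ of level $\tilde K$. Replacing $J_m$ by $J_{m+1}$ gives a Galois cover $\pi:Y'\to Y$ with group $J_m/J_{m+1}$. We pull the cycles $Z(T_i,\varphi_i)$ back to $Y'$. They are eigenvectors of this group with mutually inverse characters. Let $\cL_i\subset\pi_*\Lambda$ be the corresponding rank one summands, so that $\cL_1\otimes\cL_2=\Lambda$.

By Kisin \cite{Ki}, $Y$ has a smooth canonical model over $\Z[1/S]$, and change of level at primes of $S$ is finite \'etale. Let $\cY$ be its base change to $B$. We use the following results of Madapusi Pera \cite[Theorems 1--3]{MP2}.
\begin{itemize}
\item[(C1)] The Baily--Borel compactification has a proper model $j:\cY\hookrightarrow\cY^*$, with a stratification extending that of the generic fiber.
\item[(C2)] Locally on $B$, there is a smooth projective toroidal compactification of $\cY$ mapping to $\cY^*$, whose boundary is a relative normal crossings divisor.
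\item[(C3)] A boundary point of the closure in $\cY^*$ of a special cycle is a specialization of such a boundary point in characteristic zero.
\end{itemize}
Statement (C3) is the flatness of the boundary in \cite[Theorem 1]{MP2}, which holds at any level, applied to the Shimura varieties that make up the cycle. The models are constructed one prime at a time. At almost all primes they are normalizations of fixed Siegel models, so they glue.

The character $\chi\circ\nu$ is trivial on $\tilde K$. Therefore
\[
\epsilon([z,g])=\operatorname{sgn}(z)\,\chi(\nu(g)),\qquad z\in\cD,\ g\in\tilde G(\A_f),
\]
is a locally constant function on $Y(\C)$; here $\operatorname{sgn}=\pm1$ distinguishes the two components of $\cD$. By the reciprocity law for connected components, $\epsilon$ is defined over $F$ and is sent to $-\epsilon$ by the non-trivial automorphism of $F$. It extends to $\cY$. This function is our weight.

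\subsection{The boundary}
A boundary stratum of $\cY^*(\C)$ is given by a totally isotropic line or plane $I\subset V$ and an element $g\in\tilde G(\A_f)$. Let $\bar I\subset\bar L$ be the reduction of $g_p^{-1}I_p\cap L_p$. It is non-zero and totally isotropic. It depends only on the stratum, because $J_m$ acts trivially on $\bar L$.

\begin{prop}\label{clean}
We have $j_!\cL_i=Rj_*\cL_i$ on $\cY^*$, and this complex is locally acyclic over $B$.
\end{prop}

\begin{proof}
First work over $\C$. Let $N_I$ be the unipotent radical of the stabilizer of $I$. The stalk of $Rj_*\cL_i$ on the stratum of $(I,g)$ is the cohomology of an arithmetic group having $\Gamma=N_I(\Q)\cap g\tilde Kg^{-1}$ as a normal subgroup (\cite{Pi}). It suffices to show that $H^*(\Gamma,\cL_i)=0$.

By strong approximation, the image of $\Gamma$ in $J_m/J_{m+1}=\mathfrak{so}(\bar L)$ is the nilradical of the parabolic subalgebra stabilizing $\bar I$. The orthogonal complement of this nilradical is the parabolic subalgebra itself, which does not contain $\bar\xi$ by (b). So $\Gamma$ acts on $\cL_i$ by a character $\theta$ of order $p$. Note that $\zeta-1\in\Lambda^\times$ for $\zeta\in\mu_p$, $\zeta\ne1$. If $\theta$ is non-trivial on the center $C$ of $\Gamma$, the cohomology vanishes, since central elements act trivially on it. Otherwise each $H^k(C,\cL_i)$ is a sum of copies of $\theta$, and the same argument applies to the abelian group $\Gamma/C$.

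The sheaf $\cL_i$ is tamely ramified, since $p$ is invertible on $B$. Its extension by zero and its total direct image on the toroidal compactification (C2) are therefore locally acyclic over $B$. The same is then true of their proper direct images $j_!\cL_i$ and $Rj_*\cL_i$. The cone of $j_!\cL_i\to Rj_*\cL_i$ is locally acyclic and vanishes on the geometric generic fiber, so it is zero.
\end{proof}

\subsection{The pairing}
Let $f:\cY^*\to B$ be the structure map, and put $C_i=Rf_*j_!\cL_i(r)$. By Proposition~\ref{clean} we have $H^k(B,C_i)=H^k(\cY,\cL_i(r))$, and the cohomology sheaves of $C_i$ are lisse, with stalks
\[
H_i^k=H^k(Y_{\overline\Q},\cL_i(r)).
\]
Cup product and the trace map give $C_1\otimes^LC_2\to\Lambda(1)[-2n]$. As $2r=n+1$, we obtain
\[
\langle\ ,\ \rangle:H^{2r}(\cY,\cL_1(r))\times H^{2r}(\cY,\cL_2(r))\longrightarrow H^2(B,\Lambda(1)).
\]
The closure of $Z(T_i,\varphi_i)$ in the regular model of $Y'$ has a cycle class, which is an element $\alpha_i\in H^{2r}(\cY,\cL_i(r))$. Let $\beta_i$ be the class obtained in the same way after replacing $\varphi_{i,q}=P^2\phi$ by $\phi$. The Hecke correspondences at $q$ are finite \'etale over $B$, so $\alpha_i=P^2\beta_i$.

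\begin{lem}\label{ES}
Let $W$ be a subquotient of $H_i^k$ as a module for the Galois group and the Hecke algebra at $q$. Then $P$ annihilates $H^0(F,W)$.
\end{lem}

\begin{proof}
The Eichler--Shimura relation for Shimura varieties of Hodge type says that a geometric Frobenius $\Phi$ at $q$, acting on cohomology with coefficients in $\Lambda/\ell^a$, is a root of the Hecke polynomial. We use it in the form \cite[Theorem III]{DHKZ}; for $\GSpin$ it was first proved, as an identity of correspondences, by H.~Li \cite{Li}. The center of $\tilde G$ is connected, so the restriction on $\ell$ in \cite{DHKZ} is empty. That theorem is stated at Iwahori level. By (iii), the cohomology at hyperspecial level is a direct summand.

Since $q\equiv1\pmod p$, the center of $\tilde G(\Q_q)$ acts trivially on $Y'$. Hence the Hecke algebra acts through that of $G(\Q_q)$, and the Hecke polynomial becomes $H(x)$. Passing to the limit over $a$, we get $H(\Phi)=0$ on $H^k(Y'_{\overline\Q},\Lambda)$. The prime $q$ is inert in $F$. So $\Phi^2$ acts by $q^{2r}$ on an element whose $r$-th Tate twist is fixed by $\operatorname{Gal}(\overline\Q/F)$. As $H(x)H(-x)$ is a polynomial in $x^2$, such an element is killed by $H(q^r)H(-q^r)$.
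\end{proof}

Let $M_i$ be the quotient of $H_i^n$ by its torsion. A class $\alpha\in H^{n+1}(B,C_i)$ with trivial image in $H_i^{n+1}$ lifts uniquely to $H^{n+1}(B,\tau_{\le n}C_i)$. It therefore defines an element $a(\alpha)\in H^1(B,M_i)$. The map $a$ commutes with $P$. The group $H^1(B,M_i)$ injects into $H^1(F,M_i)$, and for a cycle class the image of $a(\alpha)$ is, up to torsion, its Abel--Jacobi class. By Lemma~\ref{ES}, the class $P\beta_i$ has trivial image in $H_i^{n+1}$.

\begin{prop}\label{cohside}
If $a(P\beta_1)$ is torsion, then $\langle\alpha_1,\epsilon\alpha_2\rangle=0$.
\end{prop}

\begin{proof}
The torsion of $H^1(B,M_1)$ is a quotient of $H^0(F,M_1\otimes\Q_\ell/\Z_\ell)$, so it is killed by $P$ by Lemma~\ref{ES}. Thus $a(\alpha_1)=Pa(P\beta_1)=0$. The class $\alpha_2$ has trivial image in $H_2^{n+1}$, and hence so has $\epsilon\alpha_2$.

The complex $\tau_{\le n}C_1\otimes^L\tau_{\le n}C_2$ lies in degrees at most $2n$. Its map to $\Lambda(1)[-2n]$ is therefore determined by the induced pairing $H_1^n\otimes H_2^n\to\Lambda(1)$, which factors through $M_1\otimes M_2$. It follows that $\langle\alpha_1,\epsilon\alpha_2\rangle=\pm a(\alpha_1)\cup a(\epsilon\alpha_2)=0$.
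\end{proof}

\section{The geometric side}\label{sec:geom}

\subsection{Special endomorphisms}
We recall the description of special cycles on the integral model, from \cite{MP1} and \cite[Part 2]{LZ}. Let $T'$ be a symmetric rational matrix of size $k$. Let $\omega=\prod\omega_w$, where $\omega_w\subset L_w^k$ is compact, open and $K_w$-stable, with equality for $w\notin S$. There is a finite unramified scheme $\cZ(T',\omega)$ over the model. It classifies $k$-tuples of special endomorphisms of the Kuga--Satake abelian scheme, with Gram matrix $T'$ and with $w$-adic realizations in $\omega_w$. It has the following properties.
\begin{itemize}
\item[(Z1)] If it has a point of characteristic $w_0\ge0$, then $T'$ is integral and positive semi-definite, and $T'\in T(\omega_w)$ for all $w\ne w_0$.
\item[(Z2)] If $k=r$ and $T'$ is positive definite, its generic fiber gives the special cycle $Z(T',\ch_\omega)$. It is smooth over $\Z_{(w)}$ when $w\notin S$ and $w\nmid\det T'$.
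\item[(Z3)] The fiber product of $\cZ(T_1,\omega_1)$ and $\cZ(T_2,\omega_2)$ is the disjoint union of the $\cZ(T',\omega_1\times\omega_2)$, over the matrices $T'$ with diagonal blocks $T_1,T_2$.
\end{itemize}
Let $\cZ_i$ be the closure in $\cY^*$ of the support of $Z(T_i,\ch_{\omega_i})$.

\subsection{The terms that vanish}

\begin{lem}\label{nocusp}
The set $\cZ_1\cap\cZ_2$ does not meet the boundary of $\cY^*$.
\end{lem}

\begin{proof}
Let $\partial_i$ be the union of the strata with $\bar I\perp\bar U_i$. It is closed, since the closure of the stratum of a plane adds only strata of lines in that plane. By (c), $\partial_1$ and $\partial_2$ are disjoint, and by (C1) their closures in $\cY^*$ remain disjoint.

In characteristic zero, a component of the special cycle is given by a pair $(\by,g)$ with $\by\in V^r$ and $g^{-1}\by\in\omega_i$. Its boundary points lie on strata $(I,g)$ with $I\perp\by$. By Theorem~\ref{local} (1), $g_p^{-1}\by$ reduces to a basis of $\bar U_i$. So these points lie in $\partial_i$. By (C3), all boundary points of $\cZ_i$ lie in the closure of $\partial_i$.
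\end{proof}

\begin{lem}\label{isolate}
The only non-empty term in {\rm(Z3)} is at most that of $T'=T$, and it is supported in characteristic $v$.
\end{lem}

\begin{proof}
Suppose the term of $T'$ has a point. By (Z1) and Theorem~\ref{local} (1), $T'$ is integral and $T'\equiv T\pmod{p^m}$. Both matrices are positive semi-definite and they have the same diagonal, so their entries are at most $\max_jT_{jj}$ in absolute value. By \eqref{deep}, $T'=T$. Since $V_v$ does not represent $T$, (Z1) shows that the point has characteristic $v$.
\end{proof}

\subsection{The supersingular term}
Put $\omega=\omega_1\times\omega_2$. The function $\varphi_1\otimes\varphi_2$ is invariant under $\prod_wK_w$. Evaluating it on the realizations at the primes of $S$ gives a function $\varphi_{12}$ on the points of $\cZ(T,\omega)$. Let $\epsilon_\fv$ be the restriction of $\epsilon$ to the fiber at $\fv$. For $w\ne v$, define the weighted orbital integral
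\[
O_w=\int_{G(\Q_w)}(\varphi_{1,w}\otimes\varphi_{2,w})(g^{-1}\bx_w)\,\chi_w(\spn g)\,dg,\qquad\operatorname{vol}(K_w)=1.
\]
By \eqref{orb} we have $O_w=c_w$.

\begin{prop}\label{count}
The scheme $\cZ(T,\omega)$ is finite and reduced, and
\[
\mathcal N:=\sum_{x\in\cZ(T,\omega)(\overline\F_v)}\varphi_{12}(x)\,\epsilon_\fv(x)=\pm(p-1)\prod_{w\ne v}O_w.
\]
\end{prop}

\begin{proof}
As $T$ has rank $n+1$, the scheme lies over the supersingular locus. Let $\tilde G'=\GSpin(V')$. By \cite[Theorem 7.2.4]{HP}, the completion of the model along this locus is
\[
\tilde G'(\Q)\backslash\RZ\times\tilde G(\A_f^v)/\tilde K^v.
\]
The Rapoport--Zink space $\RZ$ has connected components $\RZ^{(k)}$, $k\in\Z$, and $\gamma\in\tilde G'(\Q_v)$ shifts $k$ by $\ord_v\nu(\gamma)$. In this description the special quasi-endomorphisms are the elements of $V'$.

By Witt's theorem, $\tilde G'(\Q)$ is transitive on the tuples $\by\in(V')^{2r}$ with $T(\by)=T$, and the stabilizer is the center $\Q^\times$. Fix such a $\by$. Then
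\[
\cZ(T,\omega)_{\overline\F_v}=\Q^\times\backslash\RZ(\by)\times\{g\in\tilde G(\A_f^v)/\tilde K^v\mid g^{-1}\by\in\omega^v\},
\]
where $\RZ(\by)$ is the locus on which the entries of $\by$ are endomorphisms. Since $\ord_v\det T=1$, the intersection of $\RZ(\by)$ with each $\RZ^{(k)}$ is one reduced point. This is the simplest case of the local intersection formula of \cite{BY} and \cite[Theorem 1.2.1]{LZ}: the intersection is zero-dimensional, and the local Siegel series is $1-X$. The first assertion follows.

Translation by $g\in\tilde G(\A_f^v)$ multiplies $\epsilon$ by $\chi(\nu(g))$. Hence $\epsilon_\fv(y,g)=e(y)\chi(\nu(g))$ for a locally constant function $e$ on $\RZ$. Let $\gamma\in\tilde G'(\Q)$. Then $\nu(\gamma)>0$, and $\chi_v=1$ because $v$ splits. So the part of $\chi(\nu(\gamma))$ away from $v$ and $\infty$ equals $1$, and $e(\gamma y)=e(y)$. By weak approximation, $\tilde G'(\Q)$ is transitive on the components of $\RZ$. Thus $e$ is constant.

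The summand therefore depends only on the image of $g$ in $G(\A_f^v)/\prod_{w\ne v}K_w$. The number of points with a given image is
\[
\#\Bigl(\Q^\times\backslash\Z\times(\A_f^v)^\times\big/(1+p\Z_p)\prod_{w\ne p,v}\Z_w^\times\Bigr)=2\cdot\frac{p-1}2,
\]
because $a\in\Q^\times$ shifts $\Z$ by $2\ord_va$. Finally, $\by$ is a $G(\A_f^v)$-translate of $(\bx_w)_{w\ne v}$. So the sum over the images is $\pm\prod_{w\ne v}O_w$.
\end{proof}

\subsection{The conclusion}

\begin{thm}\label{geomside}
We have $\langle\alpha_1,\epsilon\alpha_2\rangle=\pm2(p-1)\bigl(\prod_{w\in S}c_w\bigr)[\fv]$, and this class is non-zero.
\end{thm}

\begin{proof}
By Proposition~\ref{clean}, the cycle class $\alpha_i$ comes from
\[
H^{2r}_{\cZ_i\cap\cY}(\cY,\cL_i(r))=H^{2r}_{\cZ_i}(\cY^*,j_!\cL_i(r)).
\]
Hence $\alpha_1\cup\epsilon\alpha_2$ has support in $\cZ_1\cap\cZ_2$. By Lemmas~\ref{nocusp} and \ref{isolate} and Proposition~\ref{count}, this is a finite set of closed points of $\cY$ above $v$. By excision the product can be computed near these points.

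By (Z2) and Proposition~\ref{gram} (3), the branches of both cycles there are regular of codimension $r$, in a regular scheme of dimension $2r$. Their fiber product is reduced, so they meet transversally. The cup product is thus the class of the zero-cycle $\sum_x\varphi_{12}(x)\epsilon(x)[x]$, the sum being over the closed points of $\cZ(T,\omega)_B$. The trace map sends it to the class of its direct image on $B$.

The fibers at $\fv$ and $\bar\fv$ are two copies of the same scheme over $\F_v$, and $\epsilon$ takes opposite values on them. So the direct image is $\mathcal N[\fv]-\mathcal N[\bar\fv]=2\mathcal N[\fv]$. By (iii) and Proposition~\ref{count}, $2\mathcal N$ is a unit of $\Lambda$. The class is non-zero by Proposition~\ref{gram} (1) and \eqref{kummer}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem \ref{main}}
Once $p$ and $q$ are fixed, condition (iii) holds for all large $\ell$. Let $\varphi$ be the function obtained from $\varphi_1$ by replacing $P^2\phi$ with $P\phi$, and let $K=J_{m+1}\prod_{w\ne p}K_w$. The group $K$ is neat. The component of $\varphi$ at $p$ vanishes on tuples with singular Gram matrix.

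For every positive definite $T'$, the cycle $Z(T',\varphi)$ is the image under $P$ of a cycle defined over $\Q$. By Lemma~\ref{ES} it becomes cohomologically trivial on $Y'$. The map $Y'\to X_K$ is finite and surjective, so the cycle is cohomologically trivial on $X_K$. By Theorem~\ref{geomside} and Proposition~\ref{cohside}, $a(P\beta_1)$ is not torsion. It is the pull-back of $\AJ_\ell(Z(T_1,\varphi))$, which is therefore non-zero. \qed

\subsection{Proof of Theorem \ref{K3}}
We work in the K3 case, where $L$ is the primitive cohomology lattice of degree $2d$ with the sign of the form reversed. Let $K'=\{g\in\SO(L_p)\mid gu=\pm u\}$.

\begin{prop}\label{fixed}
Let $\Pi$ be a smooth complex representation of $G(\Q_p)$. Suppose that for every large $m$ it contains a non-zero vector on which $J_m$ acts by $\theta_m$. Then $\Pi^{K'}$ has infinite dimension.
\end{prop}

Write $z_m$ for the non-zero class $Z(T_1,\varphi)$ constructed above with the integer $m$. The group $J_m$ acts on it by $\theta_m$. By our choice in Theorem~\ref{local} (3), it is fixed by $K^p=\prod_{w\ne p}\SO(L_w)$. Let $\Pi$ be the representation of $G(\Q_p)$ generated by the $z_m$ in $\varinjlim_{K_p}\CH^{10}(X_{K^pK_p})$. Every element of $\Pi$ is a cohomologically trivial special cycle.

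By Proposition~\ref{fixed}, $\Pi$ contains $h$ linearly independent vectors fixed by $K'$. By smoothness and compactness, there is an $N$ such that they are fixed by
\[
K[N]=K^p\times\{g\in\SO(L_p)\mid gu\equiv\pm u\bmod p^NL_p\}.
\]
The spinor norm maps $K[N]$ onto the classes of $\widehat\Z^\times$, because $M$ contains a hyperbolic plane. By strong approximation, $X_{K[N]}(\C)=(G(\Q)\cap K[N])\backslash\cD$.

Let $p^N\mid c$. The lattice $L_c=M\oplus\Z cu$ is the one attached to degree $2dc^2$. Since $-1$ acts trivially on $\cD$, the space $\cF_{2dc^2}$ is the quotient of $\cD$ by the group $\Gamma_c$ of elements of $\SO(L_c)$ acting by $\pm1$ on $L_c^\vee/L_c$. Such an element sends $u/(2dc)$ to $\pm u/(2dc)$ modulo $L_c$. It therefore preserves $L=L_c+\Z u$ and sends $u$ to $\pm u$ modulo $cL$. Hence $\Gamma_c\subset K[N]$, and we have a finite surjective map $\cF_{2dc^2}\to X_{K[N],\C}$.

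Pull-back along this map is injective on Chow groups with complex coefficients. It takes special cycles to linear combinations of Noether--Lefschetz loci. So the kernel in Theorem~\ref{K3} has dimension at least $h$ after tensoring with $\C$, and hence over $\Q$. \qed

\section{Local computations}\label{sec:local}

\subsection{Local orbital integrals}

\subsubsection{The proof of Theorem \ref{local} (1)}
Suppose $g=1+p^mA\in J_m$ fixes $\bx_i$ modulo $p^{m+1}$. Then $\bar A\in\mathfrak{so}(\bar L)$ kills $\bar U_i$, so its image lies in $\bar U_i^\perp$. By (a), $\bar\xi\bar A$ has image in $\bar U_i$. It also kills $\bar U_i$, so it is nilpotent, and $\theta_m(g)=1$. We may therefore define
\[
\varphi_{i,p}(g\bx_i+p^{m+1}\by)=\theta_m(g)^{(-1)^i},\qquad g\in J_m,\ \by\in L_p^r,
\]
and extend by zero. These functions have the stated supports and characters, and the left side of \eqref{orb} equals $1$ on $J_m$.

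Conversely, suppose the left side is non-zero at $g$. Then $g^{-1}\bx\equiv\bx\pmod{p^m}$, and $g\in\SO(L_p)$ by \eqref{unique}. Modulo $p^m$, the element $g$ fixes a self-dual summand of corank one pointwise and has determinant $1$. So $g\in J_m$.

\subsubsection{The proof of Theorem \ref{local} (2)}
The Satake transform of $P^2$ is
\[
\prod_{j=1}^r(q^nt_j^2-q^{2r})^2(q^nt_j^{-2}-q^{2r})^2.
\]
Its highest monomial is $(t_1\cdots t_r)^4$, with a power of $q$ as coefficient. The Satake isomorphism is triangular for the dominance order. Hence $P^2$ is supported on the double cosets of cocharacters $\lambda$ with $4\ge\lambda_1\ge\dots\ge\lambda_r\ge0$, and its value $b$ at $\lambda=(4,\dots,4)$ is a power of $q$. We regard $P^2$ as a function of self-dual lattices $L'=gL_q$. Then
\[
(P^2\phi)(\by)=\sum_{L'\ni q^{-4}\by}P^2(L').
\]
Every $L'$ in the support satisfies $q^4L'\subset L_q$, so $P^2\phi$ is supported in $L_q^r$.

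Let $(\be,\bff)$ be a hyperbolic tuple in $L_q$, and let $\Z_qe_0$ be its orthogonal complement in $L_q$. If $L'$ has relative position $\lambda$, then $(L'+L_q)/L_q\cong\bigoplus_j\Z/q^{\lambda_j}$. So if $L'$ lies in the support and contains $q^{-4}\be$, then $\lambda=(4,\dots,4)$ and $L'+L_q=L_q+\langle q^{-4}\be\rangle$. Taking duals gives $L'\cap L_q=\langle\be,e_0,q^4\bff\rangle$, whence $L'=\langle q^{-4}\be,e_0,q^4\bff\rangle$. Thus $(P^2\phi)(\be)=b$, and in the same way $(P^2\phi)(\bff)=b$.

Let $\Xi_q$ be a neighborhood of $(\be,\bff)$ on which $P^2\phi\otimes P^2\phi$ is constant and $\det T(\bx)$ is a unit. By \eqref{unique}, formula \eqref{orb} holds with $c_q=b^2$.

\subsubsection{The proof of Theorem \ref{local} (3)}
Let $\bx^0\in L_w^{2r}$ have non-singular Gram matrix. For a large integer $a$, put
\[
\Xi_w=\bx^0+w^aL_w^{2r},\qquad\varphi_{i,w}=\ch_{\bx_i^0+w^aL_w^r},
\]
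and let $K_w$ be the stabilizer of $\bx^0\bmod w^a$ in $\SO(L_w)$. A tuple near $\bx^0$ and its cross product form a basis of $V_w$, and the cross product is $G(\Q_w)$-equivariant. So if $\bx$ and $g^{-1}\bx$ both lie in $\Xi_w$, then $g$ is close to $1$. For large $a$, such a $g$ preserves $L_w$, lies in $K_w$, and has trivial spinor norm. This gives \eqref{orb} with $c_w=1$.

In the K3 case, let $(\be,\bff)$ be a hyperbolic basis of $M_w$. Put
\[
\Xi_w=(\be,\bff)+w^aL_w^{2r},\qquad\varphi_{1,w}=\ch_{L_w^r},\qquad\varphi_{2,w}=\ch_{\bff+w^aL_w^r},
\]
and let $K_w$ be the stabilizer of $\bff\bmod w^a$ in $\SO(L_w)$. Then \eqref{orb} holds with $c_w=1$, by \eqref{unique}. The intersection of the groups $K_w$ over all $a$ fixes a maximal isotropic subspace pointwise. It is therefore unipotent and has trivial spinor norm. The kernel of $\spn$ is open, so by compactness it contains $K_w$ for large $a$. \qed

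\subsection{The proof of Proposition \ref{fixed}}
The group $J_k/J_{2k}$ is abelian, and its characters are
\[
\theta_{k,\xi}(g)=\psi\bigl(p^{-2k}\tr(\xi(g-1))\bigr),\qquad\xi\in\fg/p^k\fg.
\]
A $\theta_{2k-1}$-eigenvector is fixed by $J_{2k}$. Decomposing it under $J_k$, we find for every large $k$ a non-zero $\theta_{k,\xi}$-eigenvector in $\Pi$ with $\xi\equiv\bar\xi\pmod p$. From now on $\xi$ and $\xi'$ denote lifts of $\bar\xi$, and $e_{k,\xi}$ is the projector onto the $\theta_{k,\xi}$-eigenspace. The ring $\Z_p[\xi]$ is $\mathcal O\times\Z_p$, where $\mathcal O$ is the unramified extension of $\Z_p$ of degree $2r$, and $L_p$ is free of rank one over it.

\begin{lem}\label{intertwine}
If $g\in G(\Q_p)$ and $e_{k,\xi}\,g\,e_{k',\xi'}\ne0$ on $\Pi$, then $k=k'$, $g\in\SO(L_p)$ and $g\xi'g^{-1}\equiv\xi\pmod{p^k}$.
\end{lem}

\begin{proof}
The characters $\theta_{k,\xi}$ and $\theta_{k',\xi'}(g^{-1}\cdot g)$ agree on $J_k\cap gJ_{k'}g^{-1}$. Evaluate them on exponentials of elements of $p^k\fg\cap p^{k'}g\fg g^{-1}$. Since $\fg$ is self-dual for the trace form, we get
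\[
p^{-2k}\xi-p^{-2k'}g\xi'g^{-1}\in p^{-k}\fg+p^{-k'}g\fg g^{-1}.
\]
Thus $p^{-2k}\xi_1=p^{-2k'}g\xi_2g^{-1}$ with $\xi_1\in\xi+p^k\fg$ and $\xi_2\in\xi'+p^{k'}\fg$. The non-zero eigenvalues of $\xi_1$ and $\xi_2$ are units, so $k=k'$. Now $gL_p$ is stable under $\Z_p[\xi_1]$. Hence it is obtained from $L_p$ by scaling its two orthogonal summands by powers of $p$. As it is self-dual, it equals $L_p$.
\end{proof}

\begin{lem}\label{average}
For each $k$ and $\xi$ there is a conjugate $K''$ of $K'$ such that averaging over $K''$ is injective on $e_{k,\xi}\Pi$.
\end{lem}

\begin{proof}
Identify $L_p$ with $R=\Z_p[x]/(xf(x))$, where $xf(x)$ is the characteristic polynomial of $\xi$. Let $a\mapsto a^*$ be the involution $x\mapsto-x$. Let $\lambda(a)$ be the coefficient of $x^{2r}$ in the basis $1,\dots,x^{2r}$. As $\xi$ is skew, the form is $\lambda(\delta ab^*)$ for a unit $\delta=\delta^*$. Changing the generator multiplies $\delta$ by a norm. Every $*$-invariant unit of $\mathcal O$ is a norm, so we may assume $\delta\in\Z_p^\times$.

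Then $E=\langle1,x,\dots,x^{r-1}\rangle$ is totally isotropic, and $u'=x^r$ has unit norm and is orthogonal to $E$. Put $e_j=x^{r-j}$, and complete these vectors to a hyperbolic basis of $M'=L_p\cap u'^\perp$, ordered as $e_1,\dots,e_r,f_r,\dots,f_1$. Let $\eta$ be the restriction of $\xi$ to $M'$ followed by the orthogonal projection to $M'$. It is skew, with $\eta e_1=0$ and $\eta e_j=e_{j-1}$ for $j>1$. So it is strictly upper triangular.

Let $t\in G(\Q_p)$ fix $u'$ and act on $M'\otimes\Q_p$ by
\[
\operatorname{diag}(p^{-2kr},\dots,p^{-2k},p^{2k},\dots,p^{2kr}).
\]
Let $K''$ be the stabilizer of the lattice $tL_p$ and of $\{\pm u'\}$. Both $tM'$ and $M_p$ are hyperbolic, so $K''$ is conjugate to $K'$ by Witt's theorem. Every element of $K''\cap\SO(L_p)$ is upper triangular modulo $p^{2k}$ on $M'$.

Let $g\in K''\cap J_k$. Then $gu'=u'$, so $\tr(\xi(g-1))=\tr(\eta(g-1)|_{M'})\equiv0\pmod{p^{2k}}$. Thus $\theta_{k,\xi}$ is trivial on $K''\cap J_k$.

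Next let $g\in K''$ satisfy $e_{k,\xi}\,g\,e_{k,\xi}\ne0$. By Lemma~\ref{intertwine}, $g$ lies in $\SO(L_p)$ and acts on $R/p^k$ as multiplication by $a=g(1)$. It preserves $E$ modulo $p^k$. So $a$ and $ax^{r-1}$ both have degree less than $r$, which forces $a$ to be a scalar. From $a^2=1$ and $\det g=a^{2r+1}=1$ we get $a=1$. Hence $g\in J_k$.

For $z\in e_{k,\xi}\Pi$ we conclude that $e_{k,\xi}\int_{K''}gz\,dg=\operatorname{vol}(K''\cap J_k)\,z$.
\end{proof}

By Lemma~\ref{average}, for every large $k$ there is a non-zero $y_k\in\Pi^{K'}$ in the subrepresentation generated by some $e_{k,\xi}\Pi$, and an element $g_k$ with $e_{k,\xi}\,g_ky_k\ne0$. By Lemma~\ref{intertwine}, the operator $e_{k,\xi}\,g_k$ kills $y_{k'}$ for $k'\ne k$. So the $y_k$ are linearly independent. \qed

\end{document}
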